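\documentclass[letterpaper]{amsart}

\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amsfonts, amssymb, hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title{Macroscopic Phase Separation in Ferroelectric Six-Vertex Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The variational principle does not determine the limit shapes of the ferroelectric six-vertex model, because it degenerates on a lens-shaped set $\mathfrak{H}$ of slopes. We find which slopes of this lens can occur. First, we show that on any domain and for any boundary data, no limit shape has a slope in $\mathfrak{H}$ off the diagonal. Thus the phase coexistence predicted by Bukman--Shore takes place on the macroscopic scale. Second, we show that the diagonal is a true exception, where planar boundary data give a planar limit shape with deviations of order $N^{1/2}$. We also identify the local statistics at almost every point whose slope lies in $\overline{\mathfrak{H}}$, and we show that on a torus with slope in $\mathfrak{H}$ the height function has no deterministic limit.
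\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Preface}

The height function of a large planar lattice model often converges, after rescaling, to a \emph{limit shape} that minimizes the integral of a surface tension. Cohn--Kenyon--Propp \cite{CKP} proved this for domino tilings, and Sheffield \cite{She} and Lammers--Tassy \cite{LT} proved it for wide classes of monotone random surfaces. The same principle was proposed for the six-vertex model by Zinn-Justin \cite{ZJ} and Palamarchuk--Reshetikhin \cite{PR}; see Bufetov \cite{Buf} for recent results under domain-wall boundary data. To identify the limit in this way, one needs the minimizer to be unique, which usually comes from strict convexity of the surface tension.

Strict convexity fails in the ferroelectric phase $\Delta > 1$. In 1995, Bukman--Shore \cite{BS} found a lens-shaped set $\mathfrak{H} \subset [0,1]^2$ of slopes, which they interpreted as a region of phase coexistence. The diagonal cuts $\mathfrak{H}$ into two halves, and the surface tension is affine on each. The same degeneracy was found in the five-vertex model by de Gier--Kenyon--Watson \cite{GKW}. A minimizer whose slopes lie well inside one of these halves can be perturbed at no cost, so there the variational principle does not say what the model does.

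Aggarwal \cite{Agg} proved that no pure state has a slope in $\mathfrak{H}$, and that each slope in $\partial \mathfrak{H}$ has exactly one. These are the Kardar--Parisi--Zhang (KPZ) states constructed in \cite{Agg18}. That theorem concerns bounded windows, and it leaves two possibilities for a domain of size $N$.

\begin{enumerate}
\item \emph{Fine mixing}: Different phases alternate on a scale between $1$ and $N$, and the limit shape takes the averaged slope, which lies in $\mathfrak{H}$.
\item \emph{Macroscopic separation}: The phases occupy regions of size comparable to $N$, and the limit shape avoids $\mathfrak{H}$.
\end{enumerate}

The ferroelectric model has been analyzed for certain special boundary conditions. With stochastic weights and free exit data it is a Markov process \cite{GS}, and its limit shapes were found in \cite{BCG, Agg20}. With domain-wall boundary data, the asymptotics of its partition function were found by Bleher--Liechty \cite{BL}. We know of no earlier result that decides between the two possibilities for general boundary data.

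We decide between them here. Off the diagonal of $\mathfrak{H}$, separation is macroscopic for every choice of boundary data, including those that force liquid regions elsewhere in the domain. On the diagonal, fine mixing does occur. On a torus, separation is macroscopic throughout $\mathfrak{H}$. The first and third of these statements also hold for the five-vertex model. We do not determine which of the remaining candidates for the limit shape is selected by given boundary data.

Our starting point is the method of \cite{Agg}. There one bounds a partition function from below by deleting paths from a KPZ state, and then uses this bound to transfer estimates from the stochastic model, whose partition function is $1$. The transfer loses a factor of $e^{o(N^2)}$. This is too much for our question, since the two possibilities above differ by less than such a factor. We need a transfer that loses only $e^{O(N)}$, uniformly in the microscopic boundary data.

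To obtain one, observe that deleting all paths beyond a given one amounts to taking the minimum of the height function and a constant. We replace this operation by the pointwise sorting of several height functions. Sorting affects weights only where two of the functions agree, and after suitable vertical shifts this happens at $O(N)$ faces. By sorting a KPZ state with the two frozen states, we produce a family of tent-shaped height functions with total weight $e^{-O(N)}$. We then push a tent through a nearly planar height function and sort again. The upper function keeps the original boundary data. The lower one inherits the planar piece but has unconstrained boundary data, so it can be estimated under the stochastic model.

Several of these ingredients have precedents. Exchanging parts of two height functions is the basis of Sheffield's cluster swapping \cite{She}, and our choice of shifts is a discrete form of the coarea formula. For the totally asymmetric exclusion process, Jensen \cite{Jen} and Varadhan \cite{Var} showed that violating the hydrodynamic equation costs more than $e^{-CN}$ for every $C$; see also Olla--Tsai \cite{OT}. Proposition \ref{stochasticflat} below is a quantitative six-vertex analog of that fact. Traveling density profiles for exclusion processes on a ring with atypical current were predicted by Bodineau--Derrida \cite{BD}.

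Throughout, $|v|$ is the sup norm of $v \in \mathbb{R}^2$, and $\osc_A f = \sup_A f - \inf_A f$. Constants may depend on the vertex weights, and those denoted $c$ and $C$ may change from line to line.

\subsection{Height Functions and Gibbs Measures}

Label each face of $\mathbb{Z}^2$ by its lower left corner. A \emph{height function} is an integer-valued function $H$ on a set of faces such that
\[
H(x-1, y) - H(x, y) \in \{0, 1\}; \qquad H(x, y) - H(x, y-1) \in \{0, 1\},
\]
whenever these differences are defined. They record the arrows on the vertical and horizontal edges, respectively. The \emph{arrow configuration} $(i_1, j_1; i_2, j_2)$ at the vertex $(x,y)$ is given by
\begin{align*}
i_1 &= H(x-1, y-1) - H(x, y-1); & j_1 &= H(x-1, y) - H(x-1, y-1); \\
i_2 &= H(x-1, y) - H(x, y); & j_2 &= H(x, y) - H(x, y-1).
\end{align*}
We assign the weights $a_1, a_2, b_1, b_2, c_1, c_2$ to the configurations
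\[
(0,0;0,0), \quad (1,1;1,1), \quad (1,0;1,0), \quad (0,1;0,1), \quad (1,0;0,1), \quad (0,1;1,0),
\]
respectively. A vertex is \emph{frozen} if it has one of the first two configurations.

A \emph{box of size $L$} is a translate of the set of faces $\Lambda_L = \{0, 1, \ldots, L\}^2$. The vertices of a box $\Lambda$ are those whose four faces lie in $\Lambda$. Its \emph{boundary} $\partial \Lambda$ consists of the faces along its four sides, and its \emph{entrance} consists of those along its south and west sides. The weight $w(H)$ of a height function on $\Lambda$ is the product of the weights of the vertices of $\Lambda$, and $H$ is \emph{admissible} if $w(H) > 0$. We use the same terms for rectangles. For a set $\mathcal{A}$ of height functions, let $W(\mathcal{A}) = \sum_{H \in \mathcal{A}} w(H)$.

\emph{Boundary data} $\mathbf{b}$ is the restriction to $\partial \Lambda$ of an admissible height function. Let $Z(\mathbf{b})$ be the total weight of the height functions on $\Lambda$ that extend $\mathbf{b}$, and let $\mathbb{P}_{\mathbf{b}}$ give each of them probability $w(H) / Z(\mathbf{b})$.

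\begin{definition}
A random height function is \emph{Gibbs on $\Lambda$} if the following holds. Condition on the arrows along all edges that do not join two vertices of $\Lambda$, and let $\mathbf{b}$ be the boundary data they induce. Then its restriction to $\Lambda$ has law $\mathbb{P}_{\mathbf{b}}$, up to an additive constant. A \emph{Gibbs measure} is a law on the arrows of $\mathbb{Z}^2$ that is Gibbs on every box. A \emph{pure state} is a translation-invariant, ergodic Gibbs measure.
\end{definition}

For $\sigma = (s,t)$, define the plane $\Pi_{\sigma}(x,y) = ty - sx$. The \emph{slope} of a function $h$ at a point of differentiability is $(-\partial_x h, \partial_y h)$. The slope of a translation-invariant measure is the pair of probabilities that a vertical and a horizontal edge carry an arrow. We say that $H$ is \emph{$m$-flat with slope $\sigma$ on $\Lambda$} if $\osc_{\Lambda} (H - \Pi_{\sigma}) \le m$, and we denote this event by $\mathcal{F}(\Lambda; \sigma, m)$.

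\subsection{Results}

We assume throughout that $a_1, a_2, b_2, c_1, c_2 > 0$, that $b_1 \ge 0$, and that
\begin{equation}
\label{ferro}
\sqrt{a_1 a_2} > \sqrt{b_1 b_2} + \sqrt{c_1 c_2}.
\end{equation}
When $b_1 > 0$, this says that $\Delta > 1$ and $a_1 a_2 > b_1 b_2$. The other half of the ferroelectric phase reduces to this one by complementing the vertical arrows and reflecting \cite[Section 1.3]{Agg}. Up to the same symmetries and a reflection in the diagonal, the case $b_1 = 0$ is the five-vertex model of \cite{GKW} with corner weight less than $1$.

By \eqref{ferro}, there are unique numbers $0 \le B_1 < B_2 < 1$ with
\[
B_1 B_2 = \frac{b_1 b_2}{a_1 a_2}; \qquad (1 - B_1)(1 - B_2) = \frac{c_1 c_2}{a_1 a_2}.
\]
Set $\kappa = \frac{1 - B_1}{1 - B_2} > 1$ and $\varphi(s) = \frac{\kappa s}{(\kappa - 1)s + 1}$. The function $\varphi$ is a strictly concave, increasing bijection of $[0,1]$. The lens, the diagonal, and the upper half of the lens are
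\begin{gather*}
\mathfrak{H} = \big\{ (s,t) \in (0,1)^2 : t < \varphi(s), \ s < \varphi(t) \big\}; \\
\mathfrak{D} = \big\{ (s,s) : s \in [0,1] \big\}; \qquad \mathfrak{H}^+ = \big\{ (s,t) \in \mathfrak{H} : s < t \big\}.
\end{gather*}

Fix a bounded, connected, open set $\Omega \subset \mathbb{R}^2$ and a point $z_0 \in \Omega$. For each $N$, let $H_N$ be a random height function that is defined on $N\Omega \cap \mathbb{Z}^2$ and is Gibbs on every box in $N \Omega$. We make no other assumption, so the boundary conditions may be fixed, free, periodic, or random. Normalize $H_N (\lfloor N z_0 \rfloor) = 0$, interpolate bilinearly, and set $h_N(z) = N^{-1} H_N (Nz)$. These functions are uniformly locally Lipschitz, so their laws are tight for uniform convergence on compact sets. A \emph{limit shape} is a subsequential limit in law $h$ of $h_N$; it may be random.

\begin{thm}
\label{shape}
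Almost surely, a limit shape has no point of differentiability at which its slope lies in $\mathfrak{H} \setminus \mathfrak{D}$.
\end{thm}

So, wherever its slope lies in $\overline{\mathfrak{H}}$, a limit shape satisfies one of the three equations
\[
\partial_y h = \varphi(-\partial_x h); \qquad -\partial_x h = \varphi(\partial_y h); \qquad \partial_x h + \partial_y h = 0.
\]
In particular, planar boundary data with slope in $\mathfrak{H} \setminus \mathfrak{D}$ never produce a planar limit shape. Theorem \ref{shape} will follow from the next estimate, which holds at all scales.

\begin{thm}
\label{flat}
For any compact set $\mathfrak{K} \subset \mathfrak{H} \setminus \mathfrak{D}$, there is a constant $c > 0$ such that the following holds. If $\sigma \in \mathfrak{K}$ and $c^{-1} \le m \le cL$, then for all boundary data $\mathbf{b}$ on $\Lambda_L$ we have
\[
\mathbb{P}_{\mathbf{b}} \big[ \mathcal{F}(\Lambda_L; \sigma, m) \big] \le e^{-cL^2/m}.
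\]
\end{thm}

One consequence removes translation invariance from the nonexistence theorem of \cite{Agg}, off the diagonal. It also covers the five-vertex model, for which nonexistence was predicted in \cite{GKW}.

\begin{cor}
\label{gibbs}
Under any Gibbs measure, almost surely $\liminf_{L \to \infty} L^{-1} \osc_{\Lambda_L}(H - \Pi_{\sigma}) > 0$ for every $\sigma \in \mathfrak{H} \setminus \mathfrak{D}$. In particular, if $b_1 = 0$, then no pure state has a slope in $\mathfrak{H}^+$.
\end{cor}

Every slope in $\partial \mathfrak{H}$ occurs in a limit shape when $b_1 > 0$, as one sees by sampling $H_N$ from the corresponding KPZ state. The following theorem shows that the slopes in $\mathfrak{D}$ occur as well, so Theorem \ref{shape} is sharp within $\overline{\mathfrak{H}}$.

\begin{thm}
\label{diagonal}
Assume $b_1 > 0$, fix $s \in (0,1)$, and let $\mathbf{b}(x,y) = \lfloor s(y-x) \rfloor$ on $\partial \Lambda_N$. There are constants $c, C > 0$ such that, for large $N$, we have with $\mathbb{P}_{\mathbf{b}}$-probability at least $1 - e^{-N^{3/2}}$ that
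\[
c N^{1/2} \le \frac{1}{N^2} \sum_{z \in \Lambda_N} \big| H(z) - \Pi_{(s,s)}(z) \big| \le C N^{1/2}.
\]
In particular, the limit shape is a plane of slope $(s,s)$. Moreover, for the weights $(1, 1, B_1, B_2, 1 - B_1, 1 - B_2)$, we have $e^{-CN^{3/2}} \le Z(\mathbf{b}) \le e^{-cN^{3/2}}$.
\end{thm}

We next describe the local statistics. Let $\zeta$ be a uniform point of $\Omega$, independent of $H_N$, and let $\mathcal{E}_N$ denote the arrows of $H_N$ as seen from the vertex $\lfloor N \zeta \rfloor$. Pass to a subsequence along which $(h_N, \zeta, \mathcal{E}_N)$ converges in law to some $(h, \zeta, \mathcal{E})$. Let $\nu_{h,z}$ be the conditional law of $\mathcal{E}$ given $h$ and $\zeta = z$. When $b_1 > 0$, Theorem 1.2 of \cite{Agg} states that there is exactly one pure state of each slope $\sigma \in \partial \mathfrak{H}$; we denote it by $\mu_{\sigma}$.

\begin{thm}
\label{local}
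Assume $b_1 > 0$. For almost every $(h,z)$ such that the slope $\sigma = (s,t)$ of $h$ at $z$ lies in $\overline{\mathfrak{H}}$, one of the following holds.
\begin{enumerate}
\item We have $\sigma \in \partial \mathfrak{H}$ and $\nu_{h,z} = \mu_{\sigma}$.
\item We have $s = t$ and $\nu_{h,z} = (1-s) \mu_{(0,0)} + s \mu_{(1,1)}$.
\end{enumerate}
\end{thm}

Finally, we consider periodic boundary conditions, with $\Omega = (0,1)^2$.

\begin{thm}
\label{torus}
Fix $(s,t) \in \mathfrak{H}$ with $s \le t$. Let $H_N$ be the height function, lifted to $\mathbb{Z}^2$, of the model on $(\mathbb{Z}/N\mathbb{Z})^2$ conditioned to have $\lfloor sN \rfloor$ vertical arrows in each row and $\lfloor tN \rfloor$ horizontal arrows in each column.
\begin{enumerate}
\item Almost surely, any limit shape satisfies $\partial_y h = \varphi(-\partial_x h)$ almost everywhere.
\item There is a constant $c > 0$ such that $N^{-2} \sum_{z \in \Lambda_{N-1}} \Var \big( H_N(z) - H_N(0) \big) \ge cN^2$ for large $N$. In particular, no limit shape is deterministic.
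\end{enumerate}
\end{thm}

When $b_1 > 0$, Theorems \ref{local} and \ref{torus} together show that the torus splits into macroscopic regions, in each of which one sees the states $\mu_{\sigma}$ with $\sigma \in \partial \mathfrak{H}$.

Section \ref{Preliminaries} collects facts about the stochastic model. Section \ref{Comparison} derives Theorems \ref{shape} and \ref{flat} and Corollary \ref{gibbs} from two propositions, and proves the first of them. Section \ref{Partition} proves the second, along with Theorem \ref{torus}. Theorems \ref{diagonal} and \ref{local} are proved in Section \ref{Remaining}.

\section{Preliminaries on the Stochastic Model}
\label{Preliminaries}

This section reduces the problem to stochastic weights and records two properties of them, namely, stationarity and approximate monotonicity.

\subsection{Gauge Transformation}

The following is Corollary 3.2 of \cite{Agg} when $b_1 > 0$. We include the proof in order to cover $b_1 = 0$.

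\begin{lem}
\label{gauge}
The measures $\mathbb{P}_{\mathbf{b}}$, and the measure in Theorem \ref{torus}, do not change if the weights are replaced by $(1, 1, B_1, B_2, 1 - B_1, 1 - B_2)$.
\end{lem}

\begin{proof}
The sums of $i_1$, $i_2$, and $j_2$ over the vertices of a box telescope, so they are determined by $\mathbf{b}$. On the torus they are fixed by the conditioning. We may therefore multiply the weight of each configuration by $\alpha_0 \alpha_1^{i_1} \alpha_2^{i_2} \alpha_3^{j_2}$, for any positive constants $\alpha_i$. The choice
\[
\alpha_0 = \frac{1}{a_1}; \qquad \alpha_2 = \frac{a_1 (1 - B_2)}{c_2}; \qquad \alpha_3 = \frac{a_1 B_2}{b_2}; \qquad \alpha_1 = \frac{a_1}{a_2 \alpha_2 \alpha_3}
\]
gives the stated weights.
\end{proof}

We use these weights from now on. All of them are at most $1$, and we let $u$ denote the smallest positive one. For each input $(i_1, j_1)$, the weights of the possible outputs sum to $1$. Hence, if values $\mathbf{e}$ are prescribed on the entrance of a rectangle, then $w$ is a probability measure on the extensions of $\mathbf{e}$. We call it the \emph{stochastic model} and denote it by $\mathfrak{S}_{\mathbf{e}}$. It can be sampled one vertex at a time, in any order for which each vertex follows its west and south neighbors.

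Consider a rectangle with sides at most $L$, and let $\mathcal{A}$ be an event that is invariant under adding constants. Up to a constant, there are at most $4^L$ choices of $\mathbf{e}$. Writing $z_*$ for the southwest face, we obtain
\begin{equation}
\label{total}
W \big( \{ H \in \mathcal{A} : |H(z_*)| \le 10L \} \big) \le (20L+1) 4^L \max_{\mathbf{e}} \mathfrak{S}_{\mathbf{e}} [\mathcal{A}] \le e^{5L} \max_{\mathbf{e}} \mathfrak{S}_{\mathbf{e}} [\mathcal{A}].
\end{equation}

\subsection{Stationarity}

The independence property behind the next lemma is Lemma A.2 of \cite{Agg18}.

\begin{lem}
\label{stationary}
Let $\sigma = (s, \varphi(s))$. Sample $G$ from the stochastic model on $\Lambda_L$ with $G(0,0) = 0$, where arrows enter independently, with probability $s$ on the south side and $\varphi(s)$ on the west side. Then, for any $m > 0$,
\[
\mathbb{P} \Big[ \max_{\Lambda_L} |G - \Pi_{\sigma}| > m \Big] \le 4(L+1)^2 e^{-m^2/2L}.
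\]
\end{lem}

\begin{proof}
Set $t = \varphi(s)$, so that $(1 - B_1) s (1-t) = (1 - B_2) t (1-s)$. This identity shows that, if the inputs $(i_1, j_1)$ at a vertex are independent Bernoulli variables with means $(s,t)$, then so are the outputs $(i_2, j_2)$. By induction, the arrows crossed by any down-right path of faces are independent Bernoulli variables with these means. Thus $-G(x,0)$ and $G(x,y) - G(x,0)$ are both binomial, with means $sx$ and $ty$. Hoeffding's inequality and a union bound complete the proof.
\end{proof}

We will also use that, under any ergodic, translation-invariant measure of slope $\sigma$,
\begin{equation}
\label{ergodic}
L^{-1} \osc_{\Lambda_L} (H - \Pi_{\sigma}) \longrightarrow 0 \quad \text{in probability, as $L \to \infty$.}
\end{equation}
This follows from the law of large numbers along rows and columns \cite[Lemma 2.5]{Agg}, applied on a grid of mesh $\varepsilon L$, together with the Lipschitz property of $H$.

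\subsection{Approximate Monotonicity}

An estimate of the following type appears in the work of Aggarwal--Corwin--Hegde \cite{ACH}. We give a direct proof of the version we need.

\begin{lem}
\label{monotone}
Let $\mathbf{e}, \mathbf{e}'$ be entrance values on $\Lambda_{\ell}$ with $\mathbf{e}' - \mathbf{e} \le r$. There is a coupling of $H \sim \mathfrak{S}_{\mathbf{e}}$ and $H' \sim \mathfrak{S}_{\mathbf{e}'}$ such that, for any $m > 0$,
\[
\mathbb{P} \big[ H'(\ell, \ell) - H(\ell, \ell) \ge r + m \big] \le 2 \ell B_2^m.
\]
\end{lem}

\begin{proof}
Sample both models one vertex at a time. Use the same output at a vertex if the two inputs agree, and independent outputs otherwise. Set $D = H' - H$ and $\theta = B_2^{-1} > 1$. The values of $D$ at adjacent faces differ by at most $1$.

At each stage, the frontier of the sampled region is a down-right path of faces from $(0, \ell)$ to $(\ell, 0)$. Let $\Phi$ be the sum of $\theta^{\max \{ D(z), D(z') \}}$ over the consecutive faces $z, z'$ of this path with $D(z) \ne D(z')$. We claim that $\Phi$ is a supermartingale.

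Sampling the vertex $(x,y)$ replaces the face $(x-1, y-1)$ of the path by $(x,y)$, and keeps its two neighbors. If $D$ takes different values at these neighbors, then the local contribution to $\Phi$ is determined by those values, and so does not change. Suppose instead that $D = k$ at both neighbors. The two models then have the same number of incoming arrows. If their inputs agree, the local contribution is $0$ before and after the step.

Otherwise, one input is $(1,0)$, the other is $(0,1)$, and $D(x-1, y-1) = k \pm 1$. With probability $(1 - B_1)(1 - B_2)$ both arrows turn, and $D(x,y) = k \pm 1$. With probability $B_1 B_2$ both go straight, and $D(x,y) = k \mp 1$. In the remaining cases $D(x,y) = k$, and the contribution vanishes. So the contribution is multiplied in expectation by at most
\[
(1 - B_1)(1 - B_2) + \theta B_1 B_2 \le 1 - B_2 + B_1 < 1,
\]
which proves the claim.

Initially $\Phi \le 2 \ell \theta^r$. The final path contains both $(0, \ell)$, where $D \le r$, and $(\ell, \ell)$. If $D(\ell, \ell) \ge r + m$, then its value of $\Phi$ is therefore at least $\theta^{r+m}$. The lemma follows from Markov's inequality.
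\end{proof}

\section{Comparison With the Stochastic Model}
\label{Comparison}

In Section \ref{Two} we state two propositions and deduce Theorem \ref{flat} and its consequences from them. The first proposition is proved in Section \ref{ProofStochastic}, and the second in Section \ref{ProofTransfer}.

\subsection{Two Estimates for Flat Height Functions}
\label{Two}

For $\sigma = (s,t) \in [0,1]^2$, there is a unique $s' \in [0,1]$ with $s' + \varphi(s') = s + t$. Define $d(\sigma)$ and $\sigma'$ by
\begin{equation}
\label{defect}
d(\sigma) = s - s'; \qquad \sigma' = \big( s', \varphi(s') \big) = \big( s - d(\sigma), t + d(\sigma) \big).
\end{equation}
The function $d$ is continuous and has the same sign as $\varphi(s) - t$. Moreover,
\begin{equation}
\label{planes}
\Pi_{\sigma'}(x,y) - \Pi_{\sigma}(x,y) = d(\sigma)(x+y).
\end{equation}
For a box $\Lambda$ of size $\ell$, abbreviate $\mathcal{F}_{\sigma}(\Lambda) = \mathcal{F} \big( \Lambda; \sigma, |d(\sigma)| \ell / 8 \big)$.

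The first proposition says that the stochastic model is rarely flat with a slope off the graph of $\varphi$.

\begin{prop}
\label{stochasticflat}
For any $\alpha \in (0,1]$, there is a constant $c > 0$ such that the following holds whenever $|d(\sigma)| \ge \alpha$. Consider the stochastic model on a box $\Lambda$, with any entrance values.
\begin{enumerate}
\item Let $\Lambda^1, \Lambda^2, \ldots \subseteq \Lambda$ be distinct cells of a square grid of mesh $\ell \ge c^{-1}$, in lexicographic order. Given the arrows at the vertices of $\Lambda^1, \ldots, \Lambda^{i-1}$, the event $\mathcal{F}_{\sigma}(\Lambda^i)$ has conditional probability at most $e^{-c \ell}$.
\item If $\Lambda' \subseteq \Lambda$ is a box of size $L'$ and $c^{-1} \le m \le cL'$, then $\mathcal{F}(\Lambda'; \sigma, m)$ has probability at most $e^{-c (L')^2/m}$.
\end{enumerate}
\end{prop}

The second transfers such an estimate to arbitrary boundary data, with a loss of surface order. It plays the role that the partition function stochastic lower bound plays in \cite{Agg}.

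\begin{prop}
\label{transfer}
For any compact set $\mathfrak{K} \subset \mathfrak{H}^+$, there are constants $\delta, C > 0$ such that the following holds for $L \ge C$. There is a box $\Lambda' \subset \Lambda_L$ of size $\lceil \delta L \rceil$ such that, for all $\sigma \in \mathfrak{K}$, all $m \le \delta L - 1$, and all boundary data $\mathbf{b}$ on $\Lambda_L$,
\[
\mathbb{P}_{\mathbf{b}} \big[ \mathcal{F}(\Lambda_L; \sigma, m) \big] \le e^{CL} \max_{\mathbf{e}} \mathfrak{S}_{\mathbf{e}} \big[ \mathcal{F}(\Lambda'; \sigma, m) \big].
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{flat} Assuming Propositions \ref{stochasticflat} and \ref{transfer}]
On the compact set $\mathfrak{K} \cap \mathfrak{H}^+$, the function $d$ is bounded below by a positive constant. For $\sigma$ in this set, the two propositions bound the probability in question by $\exp(CL - c_0 L^2/m)$, for some $c_0 > 0$. This is at most $e^{-cL^2/m}$ if $m \le cL$ and $c$ is small enough.

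Now let $\sigma = (s,t) \in \mathfrak{K}$ with $t < s$. If $b_1 > 0$, replace $H(x,y)$ by $-H(y,x)$. This exchanges $s$ with $t$, $b_1$ with $b_2$, and $c_1$ with $c_2$. It leaves $(B_1, B_2)$ unchanged, so by Lemma \ref{gauge} the previous case applies. If $b_1 = 0$, then every admissible $H$ satisfies $H(L,L) \ge H(0,0)$. Flatness would force $(s-t)L \le m$, which is false for small $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
Exhaust $\mathfrak{H} \setminus \mathfrak{D}$ by the interiors of countably many compact subsets. Let $\mathfrak{K}$ be one of them, with constant $c$ from Theorem \ref{flat}. Let $\sigma \in \mathfrak{K}$ be rational, and let $Q \subset \Omega$ be a closed square with rational corners and side $r$. The set
\[
\mathcal{O} = \big\{ f : \osc_Q (f - \Pi_{\sigma}) < cr/2 \big\}
\]
is open. If $N$ is large and $h_N \in \mathcal{O}$, then $H_N$ is $cL$-flat with slope $\sigma$ on a fixed box in $NQ$ of size $L \ge 3rN/4$. This has probability at most $e^{-L}$, and hence $\mathbb{P}[h \in \mathcal{O}] = 0$.

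So, almost surely, $h$ lies in none of these countably many sets. However, suppose $h$ is differentiable at $z$ with slope in the interior of $\mathfrak{K}$. Then $h \in \mathcal{O}$ for any rational $\sigma \in \mathfrak{K}$ within distance $c/10$ of that slope and any small enough $Q$ containing $z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gibbs}]
Take $\mathfrak{K}$ and $c$ as in the previous proof. By Theorem \ref{flat} and the Borel--Cantelli lemma, for each rational $\sigma \in \mathfrak{K}$ we almost surely have $\osc_{\Lambda_L}(H - \Pi_{\sigma}) > cL$ for all large $L$. Changing $\sigma$ by at most $c/4$ changes this oscillation by at most $cL/2$, which gives the first statement. The second follows from the first and \eqref{ergodic}.
\end{proof}

\subsection{Proof of Proposition \ref{stochasticflat}}
\label{ProofStochastic}

We first treat a single box and then use the Markov property.

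\begin{proof}[Proof of Proposition \ref{stochasticflat}]
Write $d = d(\sigma)$, and let $H$ be sampled from the stochastic model on $\Lambda_{\ell}$ with $H(0,0) = 0$. We claim that $\mathcal{F}_{\sigma}(\Lambda_{\ell})$ has probability at most $e^{-c\ell}$ for large $\ell$, uniformly in the entrance values. We may assume that $|H - \Pi_{\sigma}| \le |d| \ell / 8$ on the entrance, since otherwise the event is empty.

Suppose that $d > 0$. Let $G$ be as in Lemma \ref{stationary}, with slope $\sigma'$. Given the entrance values of $G$, couple it with $H$ by Lemma \ref{monotone}. Let $\mathcal{B}$ be the event that $|G - \Pi_{\sigma'}| \le d \ell / 8$ on $\Lambda_{\ell}$. On the entrance we have $x + y \le \ell$, so \eqref{planes} shows that $G - H \le 5 d \ell / 4$ there on $\mathcal{B}$. On $\mathcal{B} \cap \mathcal{F}_{\sigma}(\Lambda_{\ell})$, it also shows that $G(\ell, \ell) - H(\ell, \ell) \ge 7 d \ell / 4$. Therefore,
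\[
\mathbb{P} \big[ \mathcal{F}_{\sigma}(\Lambda_{\ell}) \big] \le 4(\ell+1)^2 e^{-d^2 \ell / 128} + 2 \ell B_2^{|d| \ell / 2}.
\]
If $d < 0$, the same argument applied to $H - G$ gives the same bound. This proves the claim.

For part (1), extend the grid to a partition of the vertices of $\Lambda$ into rectangles, and sample these in lexicographic order. Given the earlier rectangles, the law on $\Lambda^i$ is that of the stochastic model with some entrance values. The claim then applies.

For part (2), set $\ell = \lceil 8m/\alpha \rceil$, which is at most $L'$ if $c$ is small. The box $\Lambda'$ contains at least $(L'/2\ell)^2$ cells of a grid of mesh $\ell$. On $\mathcal{F}(\Lambda'; \sigma, m)$, the event $\mathcal{F}_{\sigma}$ holds for each of them. By part (1), this has probability at most $\exp \big( -c (L')^2 / 4 \ell \big)$, which gives part (2) after decreasing $c$.
\end{proof}

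\section{Partition Function Estimates of Surface Order}
\label{Partition}

We introduce sorting in Section \ref{Sorting} and use it to build tents in Section \ref{Tents}. These give Proposition \ref{transfer} in Section \ref{ProofTransfer} and Theorem \ref{torus} in Section \ref{Torus}.

\subsection{Sorting Height Functions}
\label{Sorting}

Given height functions $H_1, \ldots, H_n$ on a rectangle, let $H^{(1)} \le \cdots \le H^{(n)}$ be their pointwise increasing rearrangement. Their \emph{contact set} is the set of faces at which two of them agree. The next lemma extends the estimate for deleting paths given by Proposition 4.3 of \cite{Agg}.

\begin{lem}
\label{sort}
Let $H_1, \ldots, H_n$ be admissible, with contact set $S$. Then each $H^{(j)}$ is an admissible height function, and
\[
\prod_{j=1}^n w(H_j) \le u^{-4n|S|} \prod_{j=1}^n w \big( H^{(j)} \big).
\]
At most $(n!)^{4|S|+1}$ tuples of height functions have this same rearrangement.
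\end{lem}

\begin{proof}
If $B_1 > 0$, every height function is admissible. If $B_1 = 0$, admissibility means that $H(x,y) \ge H(x-1,y-1)$ everywhere. In both cases the admissible height functions are defined by bounds on differences, so they are closed under pointwise maxima and minima. Each $H^{(j)}$ is obtained from the $H_i$ by these operations.

The difference $H_i - H_j$ changes by at most $1$ between adjacent faces. So the order of $H_1, \ldots, H_n$ is constant on each connected component of the complement of $S$. At a vertex with no face in $S$, sorting therefore only permutes the $n$ arrow configurations. There are at most $4|S|$ other vertices. At each of them, the product of the $n$ weights is at most $1$ before sorting and at least $u^n$ afterwards. This proves the inequality.

Finally, the rearrangement determines $S$. The tuple is then determined by one ordering on each component of the complement of $S$, and there are at most $4|S| + 1$ components.
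\end{proof}

The contact set can be large, but a vertical shift makes it small.

\begin{lem}
\label{exchange}
For any $n \ge 2$ and $\delta \in (0,1]$, there is a constant $C > 0$ such that the following holds. Let $\mathcal{A}_1, \ldots, \mathcal{A}_n$ be finite sets of admissible height functions on $\Lambda_L$. Let $\mathcal{U}_j$ be the set of all functions that occur as the $j$-th member of the rearrangement of
\[
(H_1, H_2 + k_2, \ldots, H_n + k_n), \qquad \text{with $H_i \in \mathcal{A}_i$ and $k_i \in \{ 0, 1, \ldots, \lfloor \delta L \rfloor \}$.}
\]
Then $\prod_{j=1}^n W(\mathcal{A}_j) \le e^{CL} \prod_{j=1}^n W(\mathcal{U}_j)$.
\end{lem}

\begin{proof}
Fix $(H_1, \ldots, H_n)$, and choose the $k_i$ independently and uniformly. Two of the shifted functions agree at a given face with probability at most $(\delta L)^{-1}$. Hence some choice of shifts has a contact set of size at most $n^2 (L+1)^2 / \delta L \le 4 n^2 L / \delta$. Fix such a choice for each tuple, and map the tuple to the resulting rearrangement. By Lemma \ref{sort}, this map decreases the product of the weights by a factor of at most $e^{CL}$. Since there are at most $(L+1)^n$ choices of shifts, it is also at most $e^{CL}$-to-one. Summing over tuples gives the lemma.
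\end{proof}

\subsection{Tents}
\label{Tents}

Fix a compact set $\mathfrak{K} \subset \mathfrak{H}^+$, and let $\sigma = (s,t) \in \mathfrak{K}$. By \eqref{defect}, $\sigma$ lies strictly between $\sigma'$ and the point $\big( \frac{s+t}{2}, \frac{s+t}{2} \big)$. It is therefore in the interior of the triangle with vertices $(0,0)$, $(1,1)$, and $\sigma'$. This is the step that fails on the diagonal.

Let $o = (L/2, L/2)$, and define the \emph{tent}
\[
T(z) = \min \big\{ 0, \ \Pi_{(1,1)}(z - o), \ \Pi_{\sigma'}(z - o) \big\}.
\]
For $z \ne o$, the three numbers in this minimum are not all equal, and $\Pi_{\sigma}(z - o)$ is a convex combination of them with positive coefficients. By homogeneity and compactness, there is a constant $\gamma \in (0,1]$, depending only on $\mathfrak{K}$, such that
\begin{equation}
\label{tent}
-2 |z - o| \le T(z) - \Pi_{\sigma}(z - o) \le - \gamma |z - o|.
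\end{equation}
Set $\delta = \gamma / 30$. Let $\mathcal{T}$ be the set of admissible height functions $G$ on $\Lambda_L$ with $|G - T| \le 2 \delta L$.

\begin{lem}
\label{cheap}
There is a constant $C = C(\mathfrak{K})$ such that $W(\mathcal{T}) \ge e^{-CL}$ for all $L \ge C$.
\end{lem}

\begin{proof}
Let $\mathcal{A}_1$ consist of the function $0$, and let $\mathcal{A}_2$ consist of the function $y - x$, which equals $\Pi_{(1,1)}(z - o)$. Both have only frozen vertices, so both have weight $1$. Let $\mathcal{A}_3$ be the set of admissible $G$ with $|G(z) - \Pi_{\sigma'}(z - o)| \le \delta L$ on $\Lambda_L$. After the addition of a suitable integer, the random function of Lemma \ref{stationary} lies in $\mathcal{A}_3$ with probability at least $1/2$, for large $L$. It equals any given $G$ with probability at most $w(G)$, so $W(\mathcal{A}_3) \ge 1/2$.

Now apply Lemma \ref{exchange}. We have $\mathcal{U}_1 \subseteq \mathcal{T}$, while $W(\mathcal{U}_2)$ and $W(\mathcal{U}_3)$ are at most $e^{5L}$ by \eqref{total}. Thus $1/2 \le e^{(C+10)L} W(\mathcal{T})$.
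\end{proof}

\subsection{Proof of Proposition \ref{transfer}}
\label{ProofTransfer}

We raise the tents until they pass through the center of a flat height function, while remaining below it on the boundary.

\begin{proof}[Proof of Proposition \ref{transfer}]
Adopt the notation of Section \ref{Tents}. For large $L$, the set $\{ z : |z - o| \le \delta L \}$ contains a box $\Lambda'$ of size $\lceil \delta L \rceil$. Add an integer to $\mathbf{b}$ so that $|\mathbf{b}(0,0) - \Pi_{\sigma}(-o)| \le 1$. Let $\mathcal{A}_1$ be the set of admissible extensions of $\mathbf{b}$ that lie in $\mathcal{F}(\Lambda_L; \sigma, m)$. Each $H \in \mathcal{A}_1$ satisfies $|H(z) - \Pi_{\sigma}(z - o)| \le m + 1 \le \delta L$. Let $\mathcal{A}_2 = \{ G + \lceil 5 \delta L \rceil : G \in \mathcal{T} \}$.

Take $H \in \mathcal{A}_1$, $G \in \mathcal{A}_2$, and $0 \le k \le \delta L$. We have $3 \delta L \le G + k - T \le 8 \delta L + 1$. Together with \eqref{tent}, this yields for large $L$ that
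\[
2 \delta L - 2|z - o| \le G(z) + k - H(z) \le 10 \delta L - \gamma |z - o|.
\]
The left side is nonnegative on $\Lambda'$. The right side equals $-5 \delta L$ on $\partial \Lambda_L$. Hence $\max \{ H, G + k \}$ has boundary data $\mathbf{b}$, and $\min \{ H, G + k \}$ agrees with $H$ on $\Lambda'$.

In the notation of Lemma \ref{exchange}, the first fact gives $W(\mathcal{U}_2) \le Z(\mathbf{b})$. The second, together with \eqref{total}, gives $W(\mathcal{U}_1) \le e^{5L} \max_{\mathbf{e}} \mathfrak{S}_{\mathbf{e}} [\mathcal{F}(\Lambda'; \sigma, m)]$. That lemma then shows
\[
W(\mathcal{A}_1) W(\mathcal{T}) \le e^{CL} Z(\mathbf{b}) \max_{\mathbf{e}} \mathfrak{S}_{\mathbf{e}} \big[ \mathcal{F}(\Lambda'; \sigma, m) \big].
\]
Dividing by $Z(\mathbf{b}) W(\mathcal{T})$ and applying Lemma \ref{cheap} completes the proof.
\end{proof}

\subsection{The Torus}
\label{Torus}

Let $\sigma = (s,t)$ be as in Theorem \ref{torus}, and let $Z_N$ be the partition function of the conditioned model. Set $\sigma_N = N^{-1} \big( \lfloor sN \rfloor, \lfloor tN \rfloor \big)$. The configurations counted by $Z_N$ correspond, up to additive constants, to the admissible height functions $H$ on $\mathbb{Z}^2$ such that $H - \Pi_{\sigma_N}$ is $N\mathbb{Z}^2$-periodic.

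\begin{lem}
\label{toruslower}
There is a constant $C > 0$ such that $Z_N \ge e^{-CN}$ for large $N$.
\end{lem}

\begin{proof}
First let $s = t$. Take $H(x,y) = g(y - x)$, where the increments of $g$ equal $1$ on $\lfloor sN \rfloor$ consecutive residues modulo $N$ and $0$ on the others. This configuration has weight $(1 - B_1)^N (1 - B_2)^N$.

Now let $s < t$. We will cover the torus by tents. Use Section \ref{Tents} with $\mathfrak{K} = \{ \sigma \}$ and $L = \lfloor N/2 \rfloor$. Choose $v_1, \ldots, v_n \in \mathbb{Z}^2$, with $n$ bounded independently of $N$, so that the \emph{cores} $\{ z : |z - o - v_i| \le \delta L \}$ cover the torus. Given $G_1, \ldots, G_n \in \mathcal{T}$ and integers $k_i \in [0, \delta L]$, define
\[
\widetilde{G}_i(z) = G_i(z - v_i) + \big\lfloor \Pi_{\sigma_N}(o + v_i) \big\rfloor + k_i, \qquad \text{for $z \in \Lambda_L + v_i$.}
\]
Extend $\widetilde{G}_i$ to the translates of this box by $N \mathbb{Z}^2$, which are disjoint, so that $\widetilde{G}_i - \Pi_{\sigma_N}$ is periodic. For large $N$, \eqref{tent} shows that $\widetilde{G}_i - \Pi_{\sigma_N}$ is at least $-5 \delta L$ on its core and at most $-10 \delta L$ on the boundary of its box.

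Let $U(z)$ be the maximum of those $\widetilde{G}_i$ that are defined at $z$. The cores cover the torus, so no $\widetilde{G}_i$ attains this maximum on the boundary of its box. Around any vertex, $U$ is therefore the maximum of the functions defined on all four faces there. Hence $U$ is admissible and is counted by $Z_N$.

By averaging as in Lemma \ref{exchange}, for each tuple $(G_1, \ldots, G_n)$ we may fix the $k_i$ so that at most $CN$ faces of the torus have two of the $\widetilde{G}_i$ in agreement. Cut the vertices of the torus into a bounded number of rectangles, each contained in or disjoint from the vertex set of each box. On every rectangle, sort the functions defined on it. The largest is $U$; we call the others \emph{lower layers}.

By Lemma \ref{sort}, $\prod_i w(G_i)$ is at most $e^{CN}$ times the product of the weights of $U$ and of all lower layers. By the same lemma, at most $e^{CN}$ tuples give the same $U$ and the same lower layers. There are a bounded number of lower layers, and by \eqref{total} the possible values of each have total weight at most $e^{5N}$. The additive constant in $U$ takes $O(N)$ values. Summing over tuples thus gives $W(\mathcal{T})^n \le e^{CN} Z_N$, and we conclude by Lemma \ref{cheap}.
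\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
Cutting the torus open identifies its configurations with distinct height functions on $\Lambda_N$ that vanish at the origin. By \eqref{total} and Lemma \ref{toruslower}, any event $\mathcal{A}$ depending only on the arrows satisfies
\begin{equation}
\label{toruscompare}
\mathbb{P}[H_N \in \mathcal{A}] \le e^{CN} \max_{\mathbf{e}} \mathfrak{S}_{\mathbf{e}}[\mathcal{A}].
\end{equation}

Fix a rational $\tau \in [0,1]^2$ with $d(\tau) \ne 0$ and an integer $j \ge 1$. Consider $j^2$ cells of a grid of mesh $\ell = \lfloor N/j \rfloor$ in $\Lambda_N$. By \eqref{toruscompare} and part (1) of Proposition \ref{stochasticflat}, the probability that $\mathcal{F}_{\tau}$ holds on at least $C_1 j$ of them is at most $2^{j^2} \exp(CN - c C_1 j \ell)$. This tends to $0$ as $N \to \infty$, for a large constant $C_1$ independent of $j$.

Hence, almost surely and for every $j$, at most $C_1 j$ of the $j^2$ grid squares $Q \subseteq [0,1]^2$ of side $1/j$ satisfy $\osc_Q(h - \Pi_{\tau}) < |d(\tau)| / 9j$. Their union has area at most $C_1 / j$. If $h$ is differentiable at $z$, with slope within distance $|d(\tau)|/20$ of $\tau$, then $z$ lies in this union for all large $j$. So the set of such $z$ has measure zero. Every slope off the graph of $\varphi$ is this close to some such $\tau$. Part (1) therefore follows from Rademacher's theorem.

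For part (2), note that $d(\sigma) > 0$. By \eqref{toruscompare} and part (2) of Proposition \ref{stochasticflat}, there is $\varepsilon > 0$ such that the periodic function $g = H_N - \Pi_{\sigma_N}$ has oscillation at least $\varepsilon N$, with probability tending to $1$. Since $g$ is Lipschitz, on this event
\[
N^{-4} \sum_{z, z' \in \Lambda_{N-1}} \big( g(z) - g(z') \big)^2 \ge c N^2.
\]
By translation invariance, the increments of $g$ are stationary and have mean zero. Taking expectations gives part (2).
\end{proof}

\section{Slopes on the Diagonal and on the Boundary of the Lens}
\label{Remaining}

In this section we assume $b_1 > 0$, so that every height function is admissible. Section \ref{Extension} gives a partition function bound for the slopes that Theorem \ref{shape} allows. We apply it to Theorem \ref{diagonal} in Section \ref{ProofDiagonal} and to Theorem \ref{local} in Section \ref{ProofLocal}.

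\subsection{Extension of Boundary Data}
\label{Extension}

The following lemma is in the spirit of Section 4.2 of \cite{Agg}.

\begin{lem}
\label{extend}
For any $\eta > 0$, there is a constant $C > 0$ such that the following holds for $L \ge C$. Let $\sigma = (s,t) \in [\eta, 1 - \eta]^2$, and let $\mathbf{b}$ be boundary data on $\Lambda_L$ with $|\mathbf{b} - \Pi_{\sigma}| \le m$, where $m \le L$. Suppose either that $s = t$ and $m \ge L^{1/2}$, or that $t = \varphi(s)$ and $m \ge L^{2/3}$. Then $Z(\mathbf{b}) \ge e^{-CmL}$.
\end{lem}

\begin{proof}
Let $\mathcal{G}$ be the set of height functions $G$ on $\Lambda_L$ with $|G - \Pi_{\sigma}| \le m$. If $t = \varphi(s)$, then $W(\mathcal{G}) \ge 1/2$ by Lemma \ref{stationary}. If $s = t$, set $\ell = \lfloor m \rfloor - 1$. Let $g$ agree with $\lfloor sk \rfloor$ for $k \in \ell \mathbb{Z}$, and between consecutive such points let its increments be first $1$ and then $0$. The function $g(y - x)$ lies in $\mathcal{G}$ and has at most $CL^2/m \le CmL$ vertices that are not frozen. So $W(\mathcal{G}) \ge e^{-CmL}$ in both cases.

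Set $\rho(x,y) = \max \{ -x, 0 \} + \max \{ y, 0 \}$. Every height function on $\Lambda_L$ satisfies $H(z) - H(z') \le \rho(z - z')$. Therefore
\[
U^+(z) = \min_{z' \in \partial \Lambda_L} \big( \mathbf{b}(z') + \rho(z - z') \big); \qquad U^-(z) = \max_{z' \in \partial \Lambda_L} \big( \mathbf{b}(z') - \rho(z' - z) \big)
\]
are height functions that extend $\mathbf{b}$. For $G \in \mathcal{G}$, so is $\widehat{G} = \max \big\{ U^-, \min \{ G, U^+ \} \big\}$.

Since $\rho(v) - \Pi_{\sigma}(v) \ge \eta |v|$, we have $U^- \le G \le U^+$ at all faces whose distance from $\partial \Lambda_L$ is at least $2m/\eta$. There $\widehat{G} = G$. The two functions thus have the same arrows outside a fixed set of at most $CmL$ vertices. It follows that $w(\widehat{G}) \ge u^{CmL} w(G)$, and that the map $G \mapsto \widehat{G}$ is at most $(2m+1) 6^{CmL}$-to-one. Summing over $\mathcal{G}$ gives the lemma.
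\end{proof}

\subsection{Proof of Theorem \ref{diagonal}}
\label{ProofDiagonal}

Frozen diagonal stripes of width $\ell$ cost about $N^2/\ell$ along their sides and $N \ell$ at their ends. Balancing these gives $\ell = N^{1/2}$. Such competition between interface and boundary costs is familiar from the study of microstructure in solids; see \cite{KM}.

\begin{proof}[Proof of Theorem \ref{diagonal}]
For an extension $H$ of $\mathbf{b}$, let $K$ be its number of vertices that are not frozen, and let $A = \sum_z |H(z) - \Pi_{(s,s)}(z)|$.

The difference $H(x,y) - H(x-1,y-1)$ equals $1$ at a vertex of weight $B_2$, equals $-1$ at a vertex of weight $B_1$, and equals $0$ otherwise. (Here and below we name the four nonfrozen configurations by their weights.) The boundary values at the two ends of each diagonal agree. Hence vertices of these two types are equally numerous, and
\begin{equation}
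\label{aupper}
A \le (N+1)^2 + (N+1) K \le 4N^2 + 2NK.
\end{equation}
The number of vertices of weight $1 - B_1$ minus the number of weight $1 - B_2$ is the sum of $i_1 - i_2$ over the box, which equals $\lceil sN \rceil - \lfloor sN \rfloor \le 1$.

Set $b = \sqrt{B_1 B_2}$ and $\lambda = b + \sqrt{(1 - B_1)(1 - B_2)}$. Since $B_1 \ne B_2$, the Cauchy--Schwarz inequality gives $\lambda < 1$. Let $\widetilde{w}$ denote the stochastic weights with both parameters equal to $b / \lambda$. The two counting identities above give $w(H) \le \kappa \lambda^K \widetilde{w}(H)$. The total $\widetilde{w}$-weight of the extensions of $\mathbf{b}$ is at most $1$, so
\begin{equation}
\label{ktail}
Z(\mathbf{b}) \, \mathbb{P}_{\mathbf{b}} [K \ge k] \le \kappa \lambda^k, \qquad \text{for all $k \ge 0$.}
\end{equation}

We next claim that, for any integer $\ell \in [2, N]$,
\begin{equation}
\label{alower}
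A \ge c N^2 \ell \qquad \text{whenever} \qquad K \le N^2 / 4 \ell.
\end{equation}
Indeed, the rows contain at least $N^2 / 2\ell$ disjoint segments of $\ell$ consecutive vertices. If $K \le N^2/4\ell$, then at least $N^2 / 4\ell$ of these consist of frozen vertices. Adjacent frozen vertices have the same configuration, so along such a segment $H$ is affine with increment $0$ or $-1$. The increment of $\Pi_{(s,s)}$ is $-s$. The segment therefore contributes at least $\min \{ s, 1-s \} \lfloor \ell^2/4 \rfloor$ to $A$, which proves \eqref{alower}.

Taking $\ell = \lfloor N^{1/2} \rfloor$ in \eqref{alower} and comparing with \eqref{aupper} shows that every extension of $\mathbf{b}$ has $K \ge cN^{3/2}$. By \eqref{ktail}, we get $Z(\mathbf{b}) \le e^{-cN^{3/2}}$. Lemma \ref{extend} with $m = N^{1/2}$ gives $Z(\mathbf{b}) \ge e^{-CN^{3/2}}$.

Inserting the latter bound into \eqref{ktail}, we find a constant $C_1$ such that $K \le C_1 N^{3/2}$ with probability at least $1 - e^{-N^{3/2}}$. On this event, \eqref{aupper} gives $A \le CN^{5/2}$, and \eqref{alower} with $\ell = \lfloor N^{1/2} / 4C_1 \rfloor$ gives $A \ge cN^{5/2}$. Since $H$ is Lipschitz, the upper bound on $A$ implies that $\max |H - \Pi_{(s,s)}| = o(N)$.
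\end{proof}

\subsection{Proof of Theorem \ref{local}}
\label{ProofLocal}

We begin with a routine description of the measures $\nu_{h,z}$.

\begin{lem}
\label{young}
For almost every $(h,z)$, the measure $\nu_{h,z}$ is a translation-invariant Gibbs measure whose slope is that of $h$ at $z$.
\end{lem}

\begin{proof}
Let $\Psi$ be a bounded Lipschitz functional of the restriction of $h$ to a compact set. Let $\psi$ be smooth with compact support in $\Omega$, and let $f$ be a local function of the arrows. Write $f_v$ for $f$ evaluated on the arrows of $H_N$ as seen from $v$. Then
\begin{equation}
\label{test}
\mathbb{E} \bigg[ \Psi(h) \int_{\Omega} \psi(z) \nu_{h,z}(f) \, dz \bigg] = \lim_{N \to \infty} \mathbb{E} \bigg[ \Psi(h_N) \frac{1}{N^2} \sum_{v \in \mathbb{Z}^2} \psi \Big( \frac{v}{N} \Big) f_v \bigg].
\end{equation}
Translating $f$ changes the expectation on the right by $O(N^{-1})$, which gives translation invariance. Resampling the arrows in a box of fixed size changes $h_N$ by $O(N^{-1})$. So the limit is unchanged when $f$ is replaced by its average under this resampling, which gives the Gibbs property. If $f$ is the indicator of an arrow, then $f_v$ is a discrete derivative of $H_N$, and summation by parts identifies the slope.
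\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Theorem \ref{shape} and reflection in the diagonal, it suffices to consider slopes with $t = \varphi(s)$ or $t = s$. If the slope is $(0,0)$ or $(1,1)$, the conclusion is immediate from Lemma \ref{young}. So fix $\eta > 0$, and let $\mathfrak{C}$ be the set of slopes in $[\eta, 1 - \eta]^2$ of these two kinds.

Fix a rational $\tau \in [0,1]^2$ with $d(\tau) \ne 0$, let $c$ be the constant from Proposition \ref{stochasticflat} for $\alpha = |d(\tau)|$, and let $\ell \ge c^{-1}$ be an integer. We claim that, for almost every $(h,z)$ with slope in $\mathfrak{C}$,
\begin{equation}
\label{rare}
\nu_{h,z} \big[ \mathcal{F}_{\tau}(\Lambda_{\ell}) \big] \le e^{-c\ell}.
\end{equation}

Fix $\beta > 0$. Let $X$ be the proportion of the boxes of size $\ell$ in $\Lambda_L$ on which $\mathcal{F}_{\tau}$ holds. For large $L$, these boxes form $\ell^2$ grids, each with at least $(L/2\ell)^2$ cells. Part (1) of Proposition \ref{stochasticflat} and the Azuma--Hoeffding inequality give, for all entrance values,
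\[
\mathfrak{S}_{\mathbf{e}} \big[ X > e^{-c\ell} + \beta \big] \le \ell^2 e^{-\beta^2 L^2 / 8 \ell^2}.
\]
Suppose that $|\mathbf{b} - \Pi_{\sigma}| \le \varepsilon L$ for some $\sigma \in \mathfrak{C}$, and let $\mathbf{e}$ be the entrance values of $\mathbf{b}$. We have $\mathbb{P}_{\mathbf{b}} \le Z(\mathbf{b})^{-1} \mathfrak{S}_{\mathbf{e}}$, and $Z(\mathbf{b}) \ge e^{-C \varepsilon L^2}$ by Lemma \ref{extend}. So, for small enough $\varepsilon = \varepsilon(\eta, \beta, \ell)$, the probability $\mathbb{P}_{\mathbf{b}} [X > e^{-c\ell} + \beta]$ tends to $0$ as $L \to \infty$, uniformly in such $\mathbf{b}$.

For a closed dyadic square $Q \subset \Omega$ of side $r$, let $\mathcal{O}_Q$ be the open set of functions $f$ with $\osc_Q (f - \Pi_{\sigma}) < \varepsilon r / 2$ for some $\sigma \in \mathfrak{C}$. Apply the previous paragraph to a largest box in $NQ$. Then use \eqref{test}, with $\psi$ approximating the indicator of $Q$ and with $\Psi \ge 0$ vanishing outside $\mathcal{O}_Q$. We deduce that, almost surely,
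\[
\frac{1}{r^2} \int_Q \nu_{h,z} \big[ \mathcal{F}_{\tau}(\Lambda_{\ell}) \big] \, dz \le e^{-c\ell} + \beta \qquad \text{for every $Q$ with $h \in \mathcal{O}_Q$.}
\]
If $h$ is differentiable at $z$ with slope in $\mathfrak{C}$, then $h \in \mathcal{O}_Q$ for all small $Q$ containing $z$. The Lebesgue differentiation theorem now gives \eqref{rare}, upon letting $\beta$ tend to $0$.

By Lemma \ref{young}, $\nu_{h,z}$ is a mixture of pure states \cite[Chapter 14]{Geo}. If one of them has slope within distance $|d(\tau)|/20$ of $\tau$, then by \eqref{ergodic} the probability it gives to $\mathcal{F}_{\tau}(\Lambda_{\ell})$ tends to $1$ as $\ell \to \infty$. By \eqref{rare} and Fatou's lemma, such pure states have total mass zero in the mixture. Letting $\tau$ vary, we conclude that almost every pure state in the mixture has a slope of the form $(p, \varphi(p))$.

The average of these slopes is $(s,t)$. If $t = \varphi(s)$, then the strict concavity of $\varphi$ forces $p = s$ almost surely, and so $\nu_{h,z} = \mu_{\sigma}$ by the uniqueness theorem of \cite{Agg}. If $t = s$, then $\varphi(p) - p$ has mean zero, which forces $p \in \{ 0, 1 \}$. In that case $\nu_{h,z} = (1-s) \mu_{(0,0)} + s \mu_{(1,1)}$. Letting $\eta$ tend to $0$ finishes the proof.
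\end{proof}

\end{document}
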